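# Big Ramsey degrees of homogeneous hypergraphs with free amalgamation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dobrinen proved that the generic triangle-free graph has finite big Ramsey degrees, and Zucker extended this to all finitely constrained binary free amalgamation classes. We prove a generalization to arbitrary arity. In particular, the generic $K_n^{(r)}$-free $r$-uniform hypergraph has finite big Ramsey degrees and a big Ramsey structure for all $n\ge r\ge2$. Conversely, apart from these and the random hypergraph, no homogeneous $r$-uniform hypergraph with free amalgamation has finite big Ramsey degrees. We also determine which finitely constrained monotone free amalgamation classes, in any finite relational language, have finite big Ramsey degrees.

## 1. Introduction

Let $M$ be a countable structure in a finite relational language $L$. The *big Ramsey degree* of a finite substructure $A$ is the least $t\le\infty$ such that every finite colouring of the embeddings $A\to M$ takes at most $t$ colours inside some copy of $M$ in $M$. Colouring copies instead of embeddings divides this number by $|\mathrm{Aut}(A)|$.

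A *big Ramsey structure* [18] is an expansion of $M$ that witnesses all these degrees at once. That is, for each $A$ the degree is finite and equals the number of expansions of $A$ induced by embeddings $A\to M$, and all these expansions occur in every copy of $M$.

The *support* of a tuple is its set of entries. An *edge* of a structure is the support of a tuple in one of its relations. Two vertices are *adjacent* if they lie in a common edge, and a structure is *irreducible* if its vertices are pairwise adjacent.

A *free amalgamation class* is a class of finite structures, with a nonempty member, that is closed under isomorphism, substructures, and unions of two structures agreeing on their intersection. A finite structure belongs to such a class as soon as its irreducible substructures do. The class is *finitely constrained* if it is defined by finitely many forbidden substructures. We attribute big Ramsey properties of the Fraïssé limit to the class.

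### Previous results

Dobrinen proved that the generic triangle-free graph has finite big Ramsey degrees [7], and then treated all Henson graphs [8]. Hubička [12] gave a short proof in the triangle-free case. Zucker [19] proved finiteness for all finitely constrained free amalgamation classes in *binary* languages. Balko, Chodounský, Dobrinen, Hubička, Konečný, Vena and Zucker [3] found the exact degrees and big Ramsey structures for these classes.

In higher arity, finiteness is known for the random 3-uniform hypergraph [5] and for unrestricted structures [6]. Aranda et al. [1] announced a Ramsey theorem that allows some forbidden substructures but concerns only "type-respecting" embeddings. They conjectured that a particular ternary class has infinite degrees.

Recently Hu [11] obtained big Ramsey structures in the unrestricted case. Hu also constructed a finitely constrained ternary free amalgamation class in which a vertex has infinite degree, noting that this neither classifies such classes nor decides any specified class of hypergraphs. The classification problem is posed in [13]; see also [3, Problem 6.3.3]. To my knowledge, finiteness was not known even for the generic tetrahedron-free 3-uniform hypergraph.

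### New results

The *$m$-skeleton* $A^{(m)}$ is obtained from $A$ by deleting from the relations all tuples with support larger than $m$. For $m\ge2$, an *$m$-clique* is a finite structure with at least $m$ vertices in which every $m$-set is an edge and no edge is larger. A *$1$-clique* is any one-vertex structure. A clique $F$ determines its $m$, which we denote by $m(F)$.

For a family $\mathcal F$ of cliques, let $\mathrm{Cl}(\mathcal F)$ be the class of finite $A$ such that no $F\in\mathcal F$ embeds in $A^{(m(F))}$. We assume it has a nonempty member. Since cliques are irreducible, it is then a free amalgamation class.

**Theorem A.** *For every finite relational language and every finite family $\mathcal F$ of cliques, $\mathrm{Cl}(\mathcal F)$ has finite big Ramsey degrees and admits a big Ramsey structure.*

In a binary language the cliques are exactly the nonempty finite irreducible structures. So the finiteness theorems of [7, 8, 19] are contained in the binary case of Theorem A. The next two results show that the hypothesis is sharp.

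**Theorem B.** *Let $r\ge2$ and let $\mathcal K$ be any free amalgamation class of $r$-uniform hypergraphs, finitely constrained or not. Then $\mathcal K$ has finite big Ramsey degrees if and only if it consists of all finite $r$-uniform hypergraphs, or of all $K_n^{(r)}$-free ones for some $n\ge r$. In every other case, some hypergraph with at most $2r$ vertices has infinite degree.*

A class is *monotone* if it is closed under deleting tuples from relations. A *minimal forbidden structure* of a monotone class is a finite structure outside the class that enters it when any vertex or tuple is deleted.

**Theorem C.** *For a finitely constrained monotone free amalgamation class in a finite relational language, the following are equivalent:*

1. *it has finite big Ramsey degrees;*
2. *it admits a big Ramsey structure;*
3. *all its minimal forbidden structures are cliques.*

For example, the class of tetrahedron-free 3-uniform hypergraphs has finite degrees, while the class in which any four vertices span at most two edges does not. Theorem C also confirms the conjectured negative answer to [1, Problem 1.4]. The structure forbidden there is a ternary edge with a fourth vertex joined to its three vertices by binary edges, and this is not a clique.

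We do not compute the exact degrees, and we do not classify non-monotone classes in general languages.

### Sources of the methods

Section 3 uses Harrington's forcing method, as adapted to forbidden substructures in [7, 19]. Our "safe" systems are a higher-arity form of Zucker's age-preserving maps. Types of tuples and extension by non-edges appear in [1]; see also the related framework of [4]. The gadgets of Section 5 descend from the witnessing vertices of [7, 19]. The extraction of a big Ramsey structure is in the spirit of the transfer theorems of [15, 11].

The negative results use Todorčević's oscillation method [17], Kechris's analysis of unbounded families [16], and cylinder intersections [2]. For other arguments giving infinite degrees, see [14] and its references.

Besides basic Fraïssé theory and the forcing theorem, we use two classical results.

* **Erdős–Rado [10].** For each finite $d$ there is a cardinal $\kappa$ such that every colouring of $[\kappa]^d$ with countably many colours has an infinite homogeneous set.
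* **Erdős's box theorem [9].** Given $d,n$ and $\delta>0$, if $t$ is large enough, then every subset of density at least $\delta$ of a product of $d$ sets of size $t$ contains a product of $d$ sets of size $n$.

All results are theorems of ZFC.

## 2. Types and rules

In Sections 2–6, fix a finite family $\mathcal F$ of cliques, the class $\mathcal K=\mathrm{Cl}(\mathcal F)$, and an integer $r\ge2$ bounding the arities. A structure $C$ *contains* $F\in\mathcal F$ if $F$ embeds in $C^{(m(F))}$.

An *ordered structure* is an $L$-structure with a linear order, which is not part of $L$. We identify isomorphic finite ordered structures. Write $B\sqsubseteq C$ if $B$ is an initial segment of $C$, and call $C$ an *end-extension* of $B$.

Let $\mathcal D$ be the countable set of ordered members of $\mathcal K$, including the empty one. Every member has a proper end-extension in $\mathcal D$. In Sections 2–4, the letters $A,B,D$ denote members of $\mathcal D$. The letters $C,Y$ denote arbitrary finite ordered structures.

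### Types

For $1\le k<r$, a *type of size $k$ over $D$* is any set $p$ of atomic formulas $R(\bar u)$, with entries in $D\cup\{x_1,\dots,x_k\}$, each using at least one parameter from $D$ and at least one variable. The size is part of the data. We use the following terms.

* A *top formula* of $p$ is a member that uses all $k$ variables.
* For nonempty $I\subseteq\{1,\dots,k\}$, the *face* $p_I$ consists of the members whose variables are indexed in $I$, with these variables renumbered increasingly.
* For $B\sqsubseteq D$, the type $p|B$ consists of the members with parameters in $B$.

If $D\sqsubseteq C$ and $s\subseteq C\setminus D$ has size $k$, then $\mathrm{tp}(s/D)$ is the set of such formulas true of the increasing enumeration of $s$. Every type is realized in some $C$.

A *complex* is a set whose elements have sizes in $\{1,\dots,r-1\}$ and faces $q_I$, obeying the same identities as passage to subsequences. A *map* of complexes preserves sizes and faces. A *subcomplex* is a subset closed under faces. The types over $D$ form a finite complex $T(D)$. For $m\le r$, the nonempty subsets of $Y$ of size less than $m$ form a complex $\Delta_m(Y)$.

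Given a map $b:\Delta_m(Y)\to T(D)$, define an end-extension $D[Y,b]$ of $D$ by $Y$ as follows. Consider a tuple meeting both parts, and let $s$ be its set of entries in $Y$. The relations on this tuple are read from $b(s)$ if $|s|<m$, and are false otherwise.

Each $s\in\Delta_m(Y)$ then has type $b(s)$. Every end-extension of $D$ by $Y$ with these types has the same $m$-skeleton as $D[Y,b]$.

### Safe systems

A *system* is a map $\lambda:Q\to T(D)$ with $Q$ a finite complex. We write $\lambda|B$ for the system $q\mapsto\lambda(q)|B$, and $\lambda{\restriction}Q'$ for the restriction to a subcomplex.

A *test* on $Q$ is a triple $(F,Y,a)$, where $F\in\mathcal F$, $|Y|\le|F|$, and $a:\Delta_{m(F)}(Y)\to Q$ is a map. The number of tests is bounded in terms of $|Q|$. A test is *bad* for $\lambda$ if $D[Y,\lambda a]$ contains $F$. Let $\mathrm{Bad}(\lambda)$ be the set of bad tests.

For $B\sqsubseteq D$ we have $\mathrm{Bad}(\lambda|B)\subseteq\mathrm{Bad}(\lambda)$. Call $\lambda$ *safe over $B$* if equality holds. Two facts are immediate.

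* **(S1)** If $B\sqsubseteq B'\sqsubseteq D$, then $\lambda$ is safe over $B$ if and only if it is safe over $B'$ and $\lambda|B'$ is safe over $B$.
* **(S2)** If $\lambda$ is safe over $B$, so is $\lambda j$ for every map $j:Q'\to Q$ of finite complexes.

The next lemma is the only place where we need more about cliques than irreducibility.

**Lemma 1.** *Let $B\sqsubseteq D$ and let $Q'$ be a subcomplex of a finite complex $Q$. Consider this property of a system $\lambda:Q\to T(D)$:*

$$\text{for }q\notin Q',\text{ no top formula of }\lambda(q)\text{ has a parameter in }D\setminus B.\tag{Z}$$

*(a) If (Z) holds and $\lambda{\restriction}Q'$ is safe over $B$, then $\lambda$ is safe over $B$.*

*(b) Given systems $\lambda_0:Q\to T(B)$ and $\mu:Q'\to T(D)$ with $\mu|B=\lambda_0{\restriction}Q'$, there is a system $\lambda$ satisfying (Z), $\lambda|B=\lambda_0$ and $\lambda{\restriction}Q'=\mu$.*

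*Proof.* (a) Let $(F,Y,a)$ be bad for $\lambda$, put $m=m(F)$, and let $Z$ be the vertex set of a witnessing copy of $F$. If $Z$ misses $D\setminus B$, the test is bad for $\lambda|B$.

Otherwise fix $v\in Z\cap(D\setminus B)$ and put $Y'=Z\cap Y$. For $s\in\Delta_m(Y')$, extend $s\cup\{v\}$ to an $m$-subset $e$ of $Z$. Since $e$ is an edge, $\lambda(a(e\cap Y))$ has a top formula with parameter $v$. Hence $a(e\cap Y)\in Q'$, and so its face $a(s)$ lies in $Q'$.

The test restricted to $Y'$ is therefore a test on $Q'$ that is bad for $\lambda{\restriction}Q'$. By safety it is bad for $(\lambda{\restriction}Q')|B$. Thus $(F,Y,a)$ is bad for $\lambda|B$.

(b) Put a formula whose variables are indexed exactly by $I$ into $\lambda(q)$ if, after renumbering, either it lies in $\lambda_0(q_I)$, or $q_I\in Q'$ and it lies in $\mu(q_I)$. This criterion depends only on $q_I$, so $\lambda$ is a map. The three required properties follow from the definition. ∎

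### Operators

An *operator* $f:A\to D$ consists of an increasing embedding $e_f:A\to D$ and a map $\varphi_f:T(A)\to T(D)$ such that:

* **(O1)** the part of $\varphi_f(p)$ with parameters in $e_f[A]$ is the image of $p$ under $e_f$;
* **(O2)** $\mathrm{Bad}(\varphi_f)=\mathrm{Bad}(\mathrm{id}_{T(A)})$.

For $C\sqsupseteq A$, let $f(C)$ be the unique end-extension of $D$ by $C\setminus A$ in which each $s\in\Delta_r(C\setminus A)$ has type $\varphi_f(\mathrm{tp}(s/A))$. This action and $e_f$ determine $f$. The action commutes with deleting vertices of $C\setminus A$.

Condition (O1) says that $e_f\cup\mathrm{id}$ embeds $C$ in $f(C)$. Given (O1), condition (O2) is equivalent to:

* **(O2′)** for all $C\sqsupseteq A$ and $F\in\mathcal F$, if $f(C)$ contains $F$, then so does $C$.

To obtain (O2′) from (O2), use the test given by the part of a copy of $F$ in $C\setminus A$ and its types over $A$. For the converse, apply (O2′) to $C=A[Y,a]$. It follows that operators compose, with $(gf)(C)=g(f(C))$.

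If $A\sqsubseteq A'\in\mathcal D$, then $f(A')\in\mathcal D$ by (O2′). There is an operator

$$f^{A'}:A'\to f(A')$$

with embedding $e_f\cup\mathrm{id}$ and with $f^{A'}(C)=f(C)$ for all $C\sqsupseteq A'$. To see this, we need only check that $\mathrm{tp}(s/A')$ in $C$ determines $\mathrm{tp}(s/f(A'))$ in $f(C)$. A formula with no parameter in $D$ keeps its truth value. Any other formula is decided by $\mathrm{tp}(t/A)$, where $t$ is its set of entries outside $D$. That type is determined by $A'$ and $\mathrm{tp}(s/A')$.

### Rules

A *rule* is an operator whose embedding is the inclusion of an initial segment. Equivalently, a rule $\rho:B\to D$ is a system $T(B)\to T(D)$ that is safe over $B$ and satisfies $\rho|B=\mathrm{id}$. It inserts the block $D\setminus B$ and joins it to later sets according to their types over $B$.

Write $\mathrm{Rul}(B,D)$ for the finite set of rules $B\to D$, and $\mathrm{Rul}(B)$ for the set of all rules with domain $B$. Rules are closed under composition. If $B\sqsubseteq B'\sqsubseteq D$, then $\rho|B'$ is a rule.

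Say that an operator $g:A\to D$ *prolongs* $f:A\to B$ if $B\sqsubseteq D$, $e_g=e_f$ and $\varphi_g|B=\varphi_f$. The last condition means that deleting $D\setminus B$ from $g(C)$ always leaves $f(C)$.

**Lemma 2.** *(a) If $\lambda:Q\to T(D)$ is safe over $B$ and $\lambda|B$ is injective, then $\lambda=\rho\circ(\lambda|B)$ for some rule $\rho:B\to D$.*

*(b) $\mathrm{Rul}(B,D)\neq\varnothing$ whenever $B\sqsubseteq D$.*

*(c) An operator $g$ prolongs $f$ if and only if $g=\rho f$ for some rule $\rho$.*

*Proof.* For (a), the system $\lambda\circ(\lambda|B)^{-1}$ is defined on a subcomplex of $T(B)$ and is safe by (S2). Extend it by Lemma 1 with $\lambda_0=\mathrm{id}$.

For (b), apply (a) to the empty system, which is safe because $D\in\mathcal K$.

For the nontrivial direction of (c), apply (a) to $\varphi_g$. It is safe by (O2), and $\varphi_f$ is injective by (O1). ∎

## 3. A pigeonhole principle

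Call $\mathcal T\subseteq\mathrm{Rul}(B)$ *thick* if for every $D\sqsupseteq B$ there is $\tau\in\mathrm{Rul}(D)$ such that $\tau\rho\in\mathcal T$ for all $\rho\in\mathrm{Rul}(B,D)$.

Thick sets are nonempty. If $\mathcal T$ is thick and $B\sqsubseteq B'$, then the set

$$\{\tau\in\mathrm{Rul}(B'):\tau\pi\in\mathcal T\text{ for all }\pi\in\mathrm{Rul}(B,B')\}\tag{1}$$

is thick, directly from the definition. In particular, $\mathcal T/\sigma=\{\tau:\tau\sigma\in\mathcal T\}$ is thick for each $\sigma\in\mathrm{Rul}(B)$.

**Proposition 3.** *If a thick set $\mathcal T\subseteq\mathrm{Rul}(B)$ is partitioned into finitely many classes, then there are a class $\mathcal C$ and $\sigma\in\mathcal C$ such that $\mathcal C/\sigma$ is thick.*

*Proof.* It suffices to find any rule $\sigma$ with $\mathcal C/\sigma$ thick, since we may then replace $\sigma$ by $\tau\sigma$ for some $\tau\in\mathcal C/\sigma$.

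**The forcing.** Write $P=T(B)=\{p_1,\dots,p_d\}$ and take $\kappa$ from the Erdős–Rado theorem. Let $\langle p\rangle$ be the set of faces of $p$, including $p$. For $\alpha\in\kappa^P$, put

$$\iota_\alpha(p)=(p,\alpha{\restriction}\langle p\rangle).$$

These pairs form a complex $Q$, with $\iota_\alpha(p)_I=\iota_\alpha(p_I)$. Each $\iota_\alpha:P\to Q$ is an injective map.

A *condition* is a system $\lambda:Q_\lambda\to T(D_\lambda)$, where $Q_\lambda$ is a finite subcomplex of $Q$ and $B\sqsubseteq D_\lambda$. Put $\mu\le\lambda$ if $D_\lambda\sqsubseteq D_\mu$, $Q_\lambda\subseteq Q_\mu$, and $\mu{\restriction}Q_\lambda$ is safe over $D_\lambda$ with $(\mu{\restriction}Q_\lambda)|D_\lambda=\lambda$.

By (S1) and (S2), this is a partial order, and $\tau\lambda\le\lambda$ for every $\tau\in\mathrm{Rul}(D_\lambda)$. In particular, for each $\ell$ the conditions with $|D_\lambda|\ge\ell$ are dense.

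Let $\lambda^0_\alpha$ be the condition $\iota_\alpha^{-1}:\iota_\alpha[P]\to T(B)$. If $\lambda\le\lambda^0_\alpha$, then $\lambda\iota_\alpha$ is a rule.

Given a generic filter, call $\alpha$ *active* if $\lambda^0_\alpha$ belongs to it. For active $\alpha$ and $\ell\ge|B|$, define the rule

$$\rho_{\alpha,\ell}=(\lambda\iota_\alpha)|\ell,$$

using any $\lambda\le\lambda^0_\alpha$ in the filter with $|D_\lambda|\ge\ell$. Here $|\ell$ restricts parameters to the first $\ell$ vertices.

Any finitely many of the sets $\{\ell:\rho_{\alpha,\ell}\in\mathcal T\}$, with $\alpha$ active, have infinite intersection. Indeed, take a condition $\lambda$ below the relevant $\lambda_\alpha^0$, with $D_\lambda$ as large as we like. Thickness supplies $\tau$ such that $\tau\lambda\iota_\alpha\in\mathcal T$ for all these $\alpha$, so the claim follows by density.

Fix a name $\dot{\mathcal U}$ for a nonprincipal ultrafilter on $\omega$ containing all these sets. For each $\alpha$, choose $\lambda_\alpha\le\lambda^0_\alpha$ and a class $\mathcal C_\alpha$ such that

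$$\lambda_\alpha\Vdash\{\ell:\dot\rho_{\alpha,\ell}\in\mathcal C_\alpha\}\in\dot{\mathcal U}.\tag{2}$$

**Making the conditions uniform.** List $Q_{\lambda_\alpha}$ without repetition as $q_1(\alpha),\dots,q_{N_\alpha}(\alpha)$, with $q_i(\alpha)=\iota_\alpha(p_i)$ for $i\le d$. There are countably many possibilities for the data

$$\mathcal C_\alpha,\qquad D_{\lambda_\alpha},\qquad N_\alpha,\qquad\big(\lambda_\alpha(q_j(\alpha))\big)_{j\le N_\alpha}.$$

Identify $\alpha$ with $(\alpha(p_1),\dots,\alpha(p_d))$. By Erdős–Rado, the data are constant on the increasing tuples from some infinite $\Lambda\subseteq\kappa$. Call the first three constant values $\mathcal C,D_0,N$. The rule $\sigma=\lambda_\alpha\iota_\alpha:B\to D_0$ is also constant on these tuples. We show that $\mathcal C/\sigma$ is thick.

Fix $D\sqsupseteq D_0$. There are sets $\Lambda_1<\dots<\Lambda_d$ in $\Lambda$, each of size $|T(D)|$, such that

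$$q_j(\alpha)=q_{j'}(\beta)\ \Longrightarrow\ j=j'\qquad(\alpha,\beta\in\Lambda_1\times\dots\times\Lambda_d).\tag{3}$$

To find them, start with $d$ successive subsets of $\Lambda$ of the same large finite size. Label the relevant elements of $Q$ independently and uniformly by $1,\dots,N$. With probability $N^{-N}$, a given $\alpha$ has $q_j(\alpha)$ labelled $j$ for every $j$. So for some labelling these $\alpha$ have density at least $N^{-N}$, and the box theorem gives (3).

**Combining the conditions.** Let $O=\{\pi\sigma:\pi\in\mathrm{Rul}(D_0,D)\}$. Fix bijections $b_i:T(D)\to\Lambda_i$. For $\rho\in O$, define $\alpha_\rho(p_i)=b_i(\rho(p_i))$. Abbreviate $\iota_{\alpha_\rho}$ to $\iota_\rho$ and $\lambda_{\alpha_\rho}$ to $\lambda_\rho$, and let $Q_\rho$ be the domain of $\lambda_\rho$. Put

$$Q^*=\bigcup_{\rho\in O}Q_\rho,\qquad Q'=\bigcup_{\rho\in O}\iota_\rho[P].$$

By (3) and the constancy of the data, $\lambda^*=\bigcup_\rho\lambda_\rho$ is a system $Q^*\to T(D_0)$. Also by (3), $Q_\rho\cap Q'=\iota_\rho[P]$.

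The type $\rho(p)$ determines both $p$ and the values of $\rho$ on $\langle p\rangle$. Hence

$$\iota_\rho(p)=\iota_{\rho'}(p')\iff\rho(p)=\rho'(p').$$

So $\mu'(\iota_\rho(p))=\rho(p)$ defines an injective system $\mu':Q'\to T(D)$, and $\mu'|D_0=\lambda^*{\restriction}Q'$. Extend it by Lemma 1(b) to $\mu:Q^*\to T(D)$ satisfying (Z) and $\mu|D_0=\lambda^*$.

On $Q_\rho\cap Q'$, the system $\mu$ equals $\rho\iota_\rho^{-1}$, which is safe over $D_0$. Lemma 1(a), applied to $\mu{\restriction}Q_\rho$, gives $\mu\le\lambda_\rho$ for every $\rho\in O$.

By (2), there are $\nu\le\mu$ and $\ell$ with $|D|\le\ell\le|D_\nu|$ such that $(\nu\iota_\rho)|\ell\in\mathcal C$ for all $\rho\in O$. The system $(\nu{\restriction}Q')|\ell$ is safe over $D$, and its restriction to $D$ is the injective system $\mu'$. Lemma 2(a) gives $\tau\in\mathrm{Rul}(D)$ with $\tau\mu'=(\nu{\restriction}Q')|\ell$. Therefore

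$$\tau\rho=\tau\mu'\iota_\rho=(\nu\iota_\rho)|\ell\in\mathcal C\qquad(\rho\in O).$$

Thus $\tau\pi\in\mathcal C/\sigma$ for all $\pi\in\mathrm{Rul}(D_0,D)$, as required. ∎

## 4. A Ramsey theorem for morphisms

For nonempty $A$, let $A^-$ be $A$ without its last vertex. An operator $f$ with domain $A$ *succeeds* an operator $f_0$ with domain $A^-$ if $f$ prolongs $f_0^A$.

A *morphism* is an operator reached from an operator with empty domain by a chain of zero or more successions. Thus a morphism applies one rule before the first vertex of its domain and one rule after each vertex, working upwards. Identities are morphisms, and hence so are all rules.

A *spreading* is a family $H=(H_D)_{D\in\mathcal D}$ of morphisms such that $H_D$ has domain $D$ and, for $D\ne\varnothing$, succeeds $H_{D^-}$.

**Lemma 4.** *Let $f:A\to D$ succeed $f_0:A^-\to D_0$. Let $g$, with domain $D$, be reached by a chain of successions from $g_0$, with domain $D_0$. Then $gf$ succeeds $g_0f_0$.*

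*Consequently, morphisms are closed under composition. If $H,H'$ are spreadings, then so is the family $HH'$ given by $(HH')_D=H_{\operatorname{cod}H'_D}H'_D$.*

*Proof.* Put $D_1=f_0(A)\sqsubseteq D$, a one-vertex end-extension of $D_0$. Let $C\sqsupseteq A$. The structure $f(C)$ arises from $f_0(C)$ by inserting $D\setminus D_1$. The structure $g(f(C))$ arises from $g_0(f(C))$ by inserting vertices after $g_0(D_1)$ and before $C\setminus A$.

Hence deleting everything between $g_0(D_1)$ and $C\setminus A$ from $g(f(C))$ leaves $g_0(f_0(C))$. The embeddings of $A$ agree. So $gf$ prolongs $(g_0f_0)^A$.

Closure under composition follows by induction on $|A|$. For spreadings, apply the first assertion with $f=H'_D$ and $f_0=H'_{D^-}$. ∎

**Theorem 5.** *For every $A\in\mathcal D$ and every finite colouring $\chi$ of the morphisms with domain $A$, there is a spreading $H$ such that $\chi(H_Df)$ has the same value for all $D$ and all morphisms $f:A\to D$.*

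*Proof.* If $A\ne\varnothing$, call a morphism *tight* if it is $f_0^A$ for a morphism $f_0$ with domain $A^-$. If $A=\varnothing$, only the identity is tight. Every morphism with domain $A$ has the form $\rho g$, with $g$ tight and $\rho$ a rule.

By recursion on $|D|$, we construct a spreading $H$, thick sets $\mathcal T_D\subseteq\mathrm{Rul}(\operatorname{cod}H_D)$ containing the identity, and colours $\varepsilon(g)$ for tight $g$, such that

$$\chi(\tau H_D\rho g)=\varepsilon(g)\tag{4}$$

whenever $B\sqsubseteq D$, $g:A\to B$ is tight, $\rho\in\mathrm{Rul}(B,D)$ and $\tau\in\mathcal T_D$.

If $D=\varnothing$, let $h=\mathrm{id}$ and $\mathcal T'=\mathrm{Rul}(\varnothing)$. Otherwise let $h=(H_{D^-})^D$, and let $\mathcal T'\subseteq\mathrm{Rul}(\operatorname{cod}h)$ be the thick set obtained from $\mathcal T_{D^-}$ by (1).

Suppose $B\sqsubseteq D^-$ and $\rho\in\mathrm{Rul}(B,D)$. Deleting the last vertex of $D$ shows that $h\rho$ prolongs $H_{D^-}\circ(\rho|D^-)$. By Lemma 2(c),

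$$h\rho=\pi\circ H_{D^-}\circ(\rho|D^-)$$

for some rule $\pi$. So (4) for $D^-$ gives $\chi(\tau h\rho g)=\varepsilon(g)$ for all $\tau\in\mathcal T'$ and all tight $g:A\to B$.

It remains to handle $B=D$, where $\rho$ is the identity. Colour $\tau\in\mathcal T'$ by the finite list $(\chi(\tau hg))_g$, indexed by the tight $g:A\to D$. Take $\mathcal C$ and $\sigma$ from Proposition 3. Set $H_D=\sigma h$ and $\mathcal T_D=\mathcal C/\sigma$, and read the new colours $\varepsilon(g)$ from $\mathcal C$. This completes the recursion.

We finish by induction on $|A|$. If $A=\varnothing$, then (4) with $\tau=\mathrm{id}$ is the conclusion. Otherwise apply the induction hypothesis to the colouring $f_0\mapsto\varepsilon(f_0^A)$, obtaining a spreading $H'$. If $f:A\to D$ succeeds the morphism $f_0:A^-\to D_0$, then Lemma 4 and (4) give

$$\chi\big((HH')_Df\big)=\varepsilon\big((H'_{D_0}f_0)^A\big).$$

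The right side is constant, so $HH'$ works. ∎

## 5. Bounded envelopes

Let $M$ be the Fraïssé limit of $\mathcal K$, with vertex set $\omega$. Fix $N\ge r$ bounding the sizes of the members of $\mathcal F$. We enlarge $M$ to an ordered structure $U$.

For each $b\in\omega$ and each nonempty $Z\subseteq\{0,\dots,b\}$ with $|Z|\le N$, add a new copy $Z_b$ of the set $Z$, called a *gadget*. Place the gadgets with index $b$, each as an interval, immediately before $b$. The resulting order has type $\omega$.

Let $\pi:U\to M$ fix $M$ and send each gadget vertex to its original. The *sheets* are $M$ and the sets $Z_b\cup M_{>b}$. A tuple belongs to a relation of $U$ exactly when it lies in a sheet and its $\pi$-image belongs to that relation of $M$.

The map $\pi$ is an embedding on each sheet. A gadget vertex lies in only one sheet, so every set of pairwise adjacent vertices lies in a sheet. Hence $U$ contains no member of $\mathcal F$, and its finite initial segments belong to $\mathcal D$. Moreover:

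* **(U1)** No edge meets both a gadget and the set of vertices before that gadget.
* **(U2)** Let $b\in M$, and let $W\subseteq U_{\le b}$ consist of at most $N$ pairwise adjacent vertices. There is $W'\subseteq U_{<b}$ and an $L$-isomorphism $W\cup M_{>b}\to W'\cup M_{>b}$ fixing $M_{>b}$ pointwise.

For (U2), note that $W\cup M_{>b}$ lies in a sheet. If $W$ is nonempty, take $W'=(\pi[W])_b$.

**Proposition 6.** *For each $n$ there is $n^*$ with the following property. Every nonempty $X\subseteq M$ with $|X|\le n$ is contained in $e_f[E]$ for some morphism $f:E\to D$ with $D\sqsubseteq U$ and $|E|\le n^*$.*

*Proof.* "Bounded" will mean bounded in terms of $n$, $L$ and $\mathcal F$.

A *word* is a sequence of length between $1$ and $r-1$ with entries in $X\cup\{*\}$, whose entries from $X$ are strictly increasing. Suppose all vertices of a word $w$ lie beyond $D\sqsubseteq U$. Its type over $D$ consists of the formulas that use no starred position and are true of $w$.

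For $v\in U\setminus X$ with $v<\max X$, put

$$P_v=\{\mathrm{tp}(s/U_{\le v}):s\in\Delta_r(X_{>v})\}.$$

Call such a vertex $v$:

* *splitting* if two words beyond $v$ have the same type over $U_{<v}$ but different types over $U_{\le v}$;
* *unsafe* if the inclusion $P_v\to T(U_{\le v})$ is not safe over $U_{<v}$;
* *critical* if it is splitting or unsafe.

**The number of critical vertices is bounded.** The vertices under consideration form at most $n$ intervals on which $X_{>v}$ is constant. Within one interval, each splitting vertex strictly refines an equivalence relation on a bounded set of words. So there are boundedly many splitting vertices.

Removing them leaves boundedly many intervals $J$. Let $v'$ be the last vertex of such a $J$, and let $\lambda$ be the inclusion of $P_{v'}$. For $v\in J$, the system $\lambda|U_{\le v}$ is an isomorphism of complexes onto $P_v$. Thus $v$ is unsafe exactly when

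$$\mathrm{Bad}(\lambda|U_{<v})\subsetneq\mathrm{Bad}(\lambda|U_{\le v}).$$

There are boundedly many tests on $P_{v'}$, so this happens boundedly often.

**No vertex $b\in M\setminus X$ is critical.** Suppose a formula over $U_{\le b}$ belongs to the type of one word but not another. Its parameters lie in an edge of $U$. Moving them by (U2) gives a formula over $U_{<b}$ that distinguishes the same words. So $b$ is not splitting.

Now let $(F,Y,a)$ be bad for the inclusion of $P_b$. Let $W$ be the part in $U_{\le b}$ of a witnessing copy of $F$. Any two vertices of $W$ lie in an edge of $U_{\le b}$, or occur together in a formula of a type realized in $U$. In both cases they are adjacent in $U$.

Each $a(s)$ is the type of a subset of $M_{>b}$. So replacing $W$ by the set $W'$ from (U2) gives another copy of $F$, and the test is already bad over $U_{<b}$. Hence $b$ is not unsafe.

**The envelope.** Let $E$ be the ordered substructure consisting of $X$ and all gadgets that contain a critical vertex. Its size is bounded, and $\max E=\max X$.

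Let $v\notin E$ with $v<\max X$. Then $v$ is not critical. Put

$$P'_v=\{\mathrm{tp}(s/U_{\le v}):s\in\Delta_r(E_{>v})\}.$$

Each gadget in $E$ lies wholly on one side of $v$. By (U1), the type of $s\in\Delta_r(E_{>v})$ is the type of the word obtained by starring its gadget vertices. Since $v$ is not splitting, restriction to $U_{<v}$ is injective on $P'_v$.

Members of $P'_v\setminus P_v$ are types of words with a star, so they have no top formulas. By Lemma 1(a), the inclusion of $P'_v$ is safe over $U_{<v}$. Lemma 2(a) now gives a rule $\rho_v:U_{<v}\to U_{\le v}$ with

$$\rho_v(U_{<v}\cup E)=U_{\le v}\cup E.$$

List $E$ as $x_0<\dots<x_k$, and let $E_i$ consist of its first $i$ vertices. Let $\sigma_i$ be the composite of the rules $\rho_v$ for $x_{i-1}<v<x_i$, or for $v<x_0$ when $i=0$. An empty composite is the identity.

Define $f_0=\sigma_0$ and $f_i=\sigma_if_{i-1}^{E_i}$. Inductively, $f_i:E_i\to U_{<x_i}$ is a morphism whose embedding is the inclusion, and $f_i(E)=U_{<x_i}\cup E$. Then $f=f_k^E$ is the required morphism. ∎

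## 6. Proof of Theorem A

In this section, tuples are nonempty and have distinct entries. A *pointed structure* is a pair $(D,\bar u)$ with $D\in\mathcal D$ and $\bar u$ a tuple in $D$. A *shape* is a class of the equivalence relation generated by

$$(D,\bar u)\sim(D',e_f(\bar u))\qquad\text{for morphisms }f:D\to D'.$$

For $\bar u$ in $M$, let $\mathrm{sh}(\bar u)$ be the shape of $(D,\bar u)$, where $D\sqsubseteq U$ is finite and contains $\bar u$. By Lemma 2(b), this does not depend on $D$.

The shape of a tuple determines its quantifier-free type and the shapes of its reordered subtuples. By Proposition 6, only finitely many shapes of each length occur in $M$. The next proposition therefore shows that all big Ramsey degrees are finite.

**Proposition 7.** *For every finite colouring $c$ of the tuples of length at most $n$ in $M$, there is an embedding $g:M\to M$ such that $c(g\bar u)$ depends only on $\mathrm{sh}(\bar u)$.*

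*Proof.* By the extension property of $M$, choose embeddings $j_D:D\to M$ for $D\in\mathcal D$ such that $j_B\subseteq j_D$ whenever $B\sqsubseteq D$.

Call a pointed structure *small* if it has at most $n^*$ vertices and its tuple has length at most $n$. Choose a finite set $\mathcal E$ of pointed structures containing all small ones, together with a connecting zigzag of morphisms for each pair of small ones of the same shape.

For $(E,\bar u)\in\mathcal E$, colour a morphism $f:E\to D$ by $c(j_De_f(\bar u))$. A single spreading $H$ satisfies Theorem 5 for all these colourings. Indeed, if $H$ handles some of them and $\chi$ is the next, apply Theorem 5 to $f\mapsto\chi(H_Df)$ to obtain $H'$, and replace $H$ by $HH'$.

Let $\gamma(E,\bar u)$ be the resulting constant colour. Suppose $f:E\to E'$ is a morphism and both $(E,\bar u)$ and $(E',e_f(\bar u))$ lie in $\mathcal E$. Evaluating their colourings at $H_{E'}f$ and $H_{E'}$, respectively, shows that their $\gamma$-values agree. So on small pointed structures, $\gamma$ depends only on the shape.

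The embeddings $j_{\operatorname{cod}H_D}\circ e_{H_D}$, for finite $D\sqsubseteq U$, extend one another. Let $g$ be their union, restricted to $M$.

Given $\bar u$ in $M$ of length at most $n$, Proposition 6 supplies a small $(E,\bar u')$ and a morphism $f:E\to D\sqsubseteq U$ with $e_f(\bar u')=\bar u$. Then $c(g\bar u)=\gamma(E,\bar u')$, which depends only on $\mathrm{sh}(\bar u)$. ∎

It remains to construct a big Ramsey structure. For an embedding $\eta:M\to M$, let $\Pi_n(\eta)$ be the partition of the tuples of length at most $n$ according to $\mathrm{sh}(\eta\bar u)$. Call $\eta$ *$n$-stable* if every class of $\Pi_n(\eta)$ occurs in every copy of $M$.

An $\eta$ minimizing the number of classes is $n$-stable. If $\eta$ is $n$-stable, then it is $(n-1)$-stable, and $\eta g$ is $n$-stable for every embedding $g:M\to M$.

Let $\eta$ and $\zeta$ be $n$-stable. Apply Proposition 7 to $\mathrm{sh}\circ\zeta$, obtaining $g$. Then $\Pi_n(\eta)$ refines $\Pi_n(\zeta g\eta)$, and the latter has as many classes as $\Pi_n(\zeta)$. By symmetry, $\Pi_n(\eta)$ and $\Pi_n(\zeta)$ have equally many classes. Therefore

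$$\Pi_n(\zeta g\eta)=\Pi_n(\eta).$$

Taking $\zeta$ to be $(n+1)$-stable, we can recursively choose $n$-stable embeddings $\eta_n$ with $\Pi_n(\eta_{n+1})=\Pi_n(\eta_n)$.

Expand $M$ by one relation for each class of these partitions. The class of a tuple determines the classes of its reordered subtuples, so the classes correspond exactly to the induced expansions. Every class occurs in every copy of $M$. By Proposition 7, every finite colouring of $n$-tuples becomes constant on each class after composing with an embedding of the form $g\eta_n$. Thus the number of induced expansions of each finite substructure equals its big Ramsey degree. This proves Theorem A. ∎

## 7. A criterion for infinite degrees

Now let $\mathcal K$ be any free amalgamation class in a finite relational language. Let $M$ be its Fraïssé limit, with vertex set $\omega$.

An *obstruction* consists of disjoint finite sets $A$, $S$, $\{v\}$ with $|S|\ge2$, a structure $G\in\mathcal K$ on $A\cup S\cup\{v\}$, and a structure $G'\in\mathcal K$ on $A\cup S$, satisfying the two conditions below. A tuple is called *full* if its support contains $S$.

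* **(i)** $G$ and $G'$ agree on $S$ and on all non-full tuples from $A\cup S$.
* **(ii)** No member of $\mathcal K$ on $A\cup S\cup\{v\}$ both induces $G'$ on $A\cup S$ and agrees with $G$ on all non-full tuples.

These conditions force $A\neq\varnothing$.

**Theorem 8.** *If $\mathcal K$ has an obstruction, then some member with at most $2|S|+2$ vertices has infinite big Ramsey degree.*

Let $I$ be the set of injections $a:A\to M$, and write $\max a$ for the largest value of $a$. For an injection $y:S\to M$, say that $u\in M$ *blocks $a$ at $y$* if the map $a\cup y\cup\{v\mapsto u\}$ is injective and preserves and reflects the relations of $G$ on non-full tuples. By (ii),

$$\text{if }a\cup y\text{ embeds }G'\text{, then no vertex blocks }a\text{ at }y.\tag{5}$$

Let $\beta_y(a)$ be the least vertex that blocks $a$ at $y$, or $\infty$ if there is none. For a copy $M'\subseteq M$ of $M$, let $\mathcal B(M')$ be the closure of $\{\beta_y:y[S]\subseteq M'\}$ in the compact space $(\omega\cup\{\infty\})^I$.

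We first show that, in every copy, blocking can be delayed beyond any prescribed bound.

**Lemma 9.** *For every copy $M'$ and every $h:\omega\to\omega$, there is $\beta\in\mathcal B(M')$ such that $h(\max a)<\beta(a)<\infty$ for infinitely many $a\in I$.*

*Proof.* A *cylinder intersection* in $\Omega^S$ is a set $\bigcap_{x\in S}C_x$, where membership in $C_x$ does not depend on coordinate $x$.

For each $0<\epsilon<1$, there are a finite $\Omega$ and a set $E\subseteq\Omega^S$ of density at most $\epsilon$ such that every cylinder intersection disjoint from $E$ has density at most $\epsilon$.

To see this, put $k=|S|$ and $t=|\Omega|$, and include points in $E$ independently with probability $\epsilon/2$. The density exceeds $\epsilon$ with probability at most $1/2$. There are at most $2^{kt^{k-1}}$ cylinder intersections, and each one of density greater than $\epsilon$ is missed with probability at most $\exp(-\epsilon^2t^k/2)$. For large $t$, a suitable $E$ exists.

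**The base.** We choose vertices of $M'$ in stages $i=0,1,\dots$. At stage $i$:

1. Choose an embedding $a_i$ of $G{\restriction}A$.
2. Take $\Omega_i,E_i$ as above for $\epsilon_i=2^{-i-2}/(h(\max a_i)+2)$.
3. Choose distinct vertices $v_{i,w}$, for $w\in\Omega_i^S\setminus E_i$, so that the maps $a_i\cup\{v\mapsto v_{i,w}\}$ give copies of $G{\restriction}(A\cup\{v\})$ that are freely amalgamated over $a_i[A]$.

By free amalgamation and the extension property of $M'$, we can do this so that the structure $B_n$ induced on the first $n$ stages is their disjoint union.

**A finite extension.** Fix $n\ge1$ and put $\Omega=\prod_{i<n}\Omega_i$. An element $\mathbf w\in\Omega^S$ has components $\mathbf w_i\in\Omega_i^S$. Add the new vertices $S\times\Omega$ to $B_n$, and put $y_{\mathbf w}(x)=(x,\mathbf w(x))$. For each $i<n$ and each $\mathbf w$, place a *piece* as follows:

* if $\mathbf w_i\in E_i$, a copy of $G'$ along $a_i\cup y_{\mathbf w}$;
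* otherwise, a copy of $G$ along $a_i\cup y_{\mathbf w}\cup\{v\mapsto v_{i,\mathbf w_i}\}$.

The pieces agree on their intersections. Indeed, consider the natural projection to $A\cup S\cup\{v\}$. By (i), a tuple whose projection is non-full or lies inside $S$ is treated identically by all pieces containing it. Any other tuple in a piece determines both $\mathbf w$ and $i$, so it belongs to only one piece. Thus the union $W$ of the pieces induces each piece, and it also induces $B_n$.

Let $Z\subseteq W$ be pairwise adjacent. Then $Z$ projects injectively and meets at most one stage. If it contains $v_{i,w}$, then each of its vertices $(x,\xi)\in S\times\Omega$ satisfies $\xi_i=w(x)$. So these vertices extend to some $y_{\mathbf w}$ with $\mathbf w_i=w$. If $Z$ contains no $v_{i,w}$, extend its vertices in $S\times\Omega$ to any $y_{\mathbf w}$.

In both cases $Z$ lies in a piece. Hence $W\in\mathcal K$. Embed $W$ in $M'$ over $B_n$ and identify it with its image.

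**A random choice.** Choose $\mathbf w\in\Omega^S$ uniformly, and fix $i<n$ and $u\in M$. The event that $u$ blocks $a_i$ at $y_{\mathbf w}$ is a cylinder intersection. This is because each non-full tuple omits a member of $S$, and each inequality $u\ne y_{\mathbf w}(x)$ involves only one of at least two coordinates.

By (5), this event excludes $\mathbf w_i\in E_i$. After we fix the components $\mathbf w_j$ for $j\ne i$, it becomes a cylinder intersection in $\Omega_i^S$ disjoint from $E_i$. Its probability is therefore at most $\epsilon_i$.

So the probability that either $\mathbf w_i\in E_i$, or some $u\le h(\max a_i)$ blocks $a_i$ at $y_{\mathbf w}$, is at most $2^{-i-2}$. Some $\mathbf w$ avoids these events for all $i<n$. Since $v_{i,\mathbf w_i}$ blocks $a_i$, the map $y^n=y_{\mathbf w}$ satisfies

$$h(\max a_i)<\beta_{y^n}(a_i)\le\max_w v_{i,w}\qquad(i<n).$$

These bounds do not depend on $n$. Any cluster point of the sequence $(\beta_{y^n})$ is as required. ∎

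*Proof of Theorem 8.* For $\beta:I\to\omega\cup\{\infty\}$, define an increasing sequence $c(\beta)$ by $c_0=0$ and

$$c_{j+1}=1+\max\big(\{c_j\}\cup\{\beta(a):\max a\le c_j,\ \beta(a)<\infty\}\big).$$

Let $c(\beta)_{<z}$ be its set of entries below $z$. This set depends only on the values $\beta(a)$ with $\max a<z$.

For finite $C,C'\subseteq\omega$, let $\mathrm{osc}(C,C')$ be the number of pairs $p<p'$ of consecutive elements of $C\cup C'$ with $p\in C\setminus C'$ and $p'\in C'\setminus C$. Let $\beta_y^{z'}$ be obtained from $\beta_y$ by replacing all values at least $z'$ by $\infty$. For injections $y,y':S\to M$ and vertices $z,z'\in M$, put

$$o(y,y',z,z')=\mathrm{osc}\big(c(\beta_y^{z'})_{<z},\ c(\beta_{y'}^{z'})_{<z}\big).$$

We claim that $o$ takes every value in $\omega$ on every copy $M'$.

Call a family of sequences *bounded* if one function eventually dominates all its members. A countable union of bounded families is bounded. If $\beta(a)<\infty$ and $t=\max a$, then $\beta(a)<c_{t+1}$, because $c_t\ge t$. So Lemma 9 shows that

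$$\mathcal X=\{c(\beta):\beta\in\mathcal B(M')\}$$

is unbounded.

Call a finite sequence *large* if its extensions in $\mathcal X$ form an unbounded family. Call it *branching* if infinitely many of its one-term extensions are large. The empty sequence is large.

Every large sequence $s$ has a branching extension. Otherwise its large extensions would form a finitely branching tree, whose set of branches is bounded. Every other member of $\mathcal X$ extending $s$ extends one of countably many non-large sequences. So $s$ would not be large.

Choose a branching sequence $s_0=t_0$. Given branching $s_j,t_j$, choose successively:

* a vertex $z_j\in M'$ above all their entries;
* a branching proper extension $s_{j+1}$ of $s_j$ whose new entries exceed $z_j$;
* a branching proper extension $t_{j+1}$ of $t_j$ whose new entries exceed $\max s_{j+1}$.

The new blocks alternate, so $\mathrm{osc}(s_j,t_j)=j$.

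Fix $j$, and take $\beta,\beta'\in\mathcal B(M')$ such that $c(\beta)$ extends $s_{j+1}$ and $c(\beta')$ extends $t_{j+1}$. Choose $z'\in M'$ above all finite values of $\beta$ and $\beta'$ on the finite set $\{a:\max a<z_j\}$. By the definition of $\mathcal B(M')$, there are $y,y'$ in $M'$ such that $\beta_y^{z'}=\beta$ and $\beta_{y'}^{z'}=\beta'$ on this set. Then

$$o(y,y',z_j,z')=\mathrm{osc}(s_j,t_j)=j,$$

which proves the claim.

The tuples $(y,y',z,z')$, with repetitions allowed, have finitely many quantifier-free types. The tuples of each type correspond to the embeddings of one structure with at most $2|S|+2$ vertices. Suppose all these structures had finite degrees, and let $t$ be the sum of the degrees over the types. By passing to successive subcopies, we could reduce any finite colouring of these tuples to at most $t$ colours. The colouring $o\bmod(t+1)$ contradicts this. ∎

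## 8. The two classifications

We use a simple observation. If some but not all $m$-subsets of a finite set are edges, then there are an $(m-1)$-set $S$ and vertices $a,b\notin S$ such that $S\cup\{a\}$ is an edge and $S\cup\{b\}$ is not. To find them, pass from an edge to a non-edge by changing one vertex at a time.

### Proof of Theorem B

Use a single $r$-ary relation. The $r$-uniform hypergraphs are defined by forbidding the finitely many cliques $F$ with $|F|=m(F)$ that are not $r$-uniform hypergraphs. The hypergraph $K_n^{(r)}$ is also a clique. So Theorem A applies to all the listed classes.

Conversely, let $\mathcal K$ be a free amalgamation class that is not listed. It contains all edgeless hypergraphs. Let $\mathcal K^+$ be the class of $K_n^{(r)}$-free hypergraphs, where $n$ is least with $K_n^{(r)}\notin\mathcal K$. If there is no such $n$, let $\mathcal K^+$ be the class of all finite $r$-uniform hypergraphs. Then $\mathcal K\subsetneq\mathcal K^+$.

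Choose $F\in\mathcal K^+\setminus\mathcal K$ with the fewest vertices and, subject to this, the fewest edges. Deleting any vertex or edge from $F$ gives a member of $\mathcal K$. The hypergraph $F$ is irreducible, has an edge, and is not complete. In particular, $r\ge3$.

Take $S,a,b$ from the observation, with $|S|=r-1$. Let $F^-\in\mathcal K$ be $F$ without the edge $S\cup\{a\}$.

Take two copies $F_1,F_2$ of $F$ that have the same copy of $S$ and whose vertex sets intersect exactly in $S\cup\{v\}$. Here $v$ plays the role of $b$ in $F_1$ and of $a$ in $F_2$. In both corresponding copies $F_1^-,F_2^-$, the set $S\cup\{v\}$ is a non-edge. Thus

$$G=F_1^-\cup F_2^-,\qquad G'=(F_1-v)\cup(F_2-v)$$

are free amalgams and belong to $\mathcal K$. Let $A$ be the set of vertices outside $S\cup\{v\}$.

The hypergraphs $G-v$ and $G'$ differ in one edge, which contains $S$. So (i) holds. In a hypergraph as in (ii), only the status of $S\cup\{v\}$ is unspecified. If it is a non-edge, the hypergraph induces $F_1$. If it is an edge, the hypergraph induces $F_2$. So (ii) holds.

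Theorem 8 now gives a hypergraph of infinite degree with at most $2(r-1)+2=2r$ vertices. ∎

### Proof of Theorem C

Let $\mathcal K$ be the class. It has finitely many minimal forbidden structures up to isomorphism.

**(3) implies (2).** Let $\mathcal F$ consist of all structures obtained from a minimal forbidden $F$ by adding any set of tuples whose supports have size at most $m(F)$. This is a finite family of cliques. By monotonicity, $\mathcal K=\mathrm{Cl}(\mathcal F)$. Apply Theorem A.

**(2) implies (1)** by definition.

**(1) implies (3).** Suppose a minimal forbidden structure $F$ is not a clique. It is irreducible and has at least two vertices. Let $m$ be the largest size of an edge of $F$. Not all $m$-sets are edges, so irreducibility gives $m\ge3$.

Choose an $(m-1)$-set $S$ and vertices $a,v\notin S$ such that $S\cup\{a\}$ is an edge and $S\cup\{v\}$ is not. By maximality of $m$, no edge contains $S\cup\{v\}$.

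Put $A=F\setminus(S\cup\{v\})$ and $G'=F-v$. Obtain $G$ from $F$ by deleting all tuples with support $S\cup\{a\}$. Both structures belong to $\mathcal K$ by minimality, and (i) holds.

A structure as in (ii) would contain every relation tuple of $F$. Those avoiding $v$ come from $G'$, and those containing $v$ are non-full and come from $G$. By monotonicity, such a structure is not in $\mathcal K$. So we have an obstruction, and Theorem 8 shows that (1) fails. ∎
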